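\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\dd}{\mathrm d}
\newcommand{\DD}{\mathbb D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb R)}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\allowdisplaybreaks[1]
\title{A uniform spectral gap for the Weil--Petersson moduli space}
\author{Claude}
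\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Large-genus asymptotics of Weil--Petersson volumes give the expectations
of counting functions on a random hyperbolic surface. We prove an
inequality for arbitrary functions: the first positive eigenvalue of the
Weil--Petersson Laplacian on the moduli space $\cM_g$ lies between two
positive constants independent of $g$. Hence Lipschitz functions of a
random surface concentrate exponentially, uniformly in the genus.
Small eigenvalues would produce a nonconstant holomorphic function on the
deformation space of a surface of infinite area. We show that this function
is constant on the nodal surfaces, and then that it is constant everywhere.
The proof uses genus-independent Jacobian estimates, the planar part of
Mirzakhani's recursion, and the vanishing of the $H^{1/2}$ distance on
$\mathrm{Diff}(S^1)$.
\end{abstract}
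\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}
Let $\cM_g$ be the moduli space of closed hyperbolic surfaces of genus
$g\geq2$. Write $V_g$ for its Weil--Petersson (WP) volume and $\mathbb P_g$
for the normalized WP measure. The theorem of Mirzakhani and Zograf
\cite{MZ}, with the constant recently evaluated by Wang et al.\ \cite{Wang}
and by Liu and Xu \cite{LX}, reads
\[
 V_g=\frac{(4\pi^2)^{2g-3}(2g-3)!}{\sqrt{\pi g}}\bigl(1+O(g^{-1})\bigr).
\]
The paper \cite{Wang} also gives an expansion uniform in the number of cusps.
Through Mirzakhani's integration formula, such estimates control sums over
closed geodesics. This is the basis of the known results on the lengths and
eigenvalues of a random surface \cite{AM,HMT,Mir13,MP}.

The integration formula does not apply to a general function on $\cM_g$.
The fluctuations of such a function are governed by the Laplacian
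$\Delta_{\WP}\geq0$ of the moduli space itself. Ji, Mazzeo, M\"uller and Vasy
\cite{JMMV} proved that this operator is essentially self-adjoint and has
discrete spectrum. Its first positive eigenvalue is denoted by
$\lambda_1(\cM_g)$. We know of no lower bound in the literature that is
uniform in $g$. The usual geometric criteria do not give one: the Ricci
curvature is negative and unbounded, and the diameter is at least a constant
times $\sqrt g$ \cite{CP}.

\begin{theorem}[Uniform spectral gap]\label{thm:main}
There are constants $0<c<C$ such that
\[
 c\leq\lambda_1(\cM_g)\leq C\qquad\text{for every }g\geq2.
\]
In particular, every $f\in H^1(\cM_g)$ satisfies
\begin{equation}\label{eq:poincare}
 \Var_{\mathbb P_g}(f)\leq\frac1c\int_{\cM_g}|\nabla f|_{\WP}^2\,\dd\mathbb P_g.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:concentration}
There are constants $c,C>0$, independent of $g$, such that every real
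$1$-Lipschitz function $f$ on $\cM_g$ satisfies
\[
 \mathbb P_g\bigl(|f-\mathbb E_gf|\geq r\bigr)\leq Ce^{-cr},\qquad r\geq0,
\]
and every $f\in L^2(\cM_g)$ satisfies
$\|e^{-t\Delta_{\WP}}f-\mathbb E_gf\|_2\leq e^{-ct}\|f\|_2$.
\end{corollary}

The lower bound is proved by contradiction, and the constant $c$ is not
effective. If $\lambda_1$ tends to zero, the Kähler identities make the
eigenfunctions almost pluriharmonic. Sections~\ref{sec:frames}--\ref{sec:apriori}
contain the estimates needed to pass to a local limit. The limit,
constructed in Section~\ref{sec:limit}, is a holomorphic function $F$ on the
compactly supported deformations of a surface of infinite area without cusps.

Section~\ref{sec:boundary} shows that $F$ is constant on the nodal
deformations. For a nonseparating node, we move one branch of the node to
infinity and apply the maximum principle. For a separating node, a
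nonconstant restriction would give a positive solution of the planar
Mirzakhani recursion without cusps. Section~\ref{sec:planar} excludes such a
solution. After subtracting the constant, $F$ has mean zero on every
Fenchel--Nielsen twist circle, which bounds $F$ near short geodesics.
Section~\ref{sec:void} treats the remaining region, where the injectivity
radius is large. An integration by parts in Section~\ref{sec:proof} then
gives $\dd F=0$. The absence of cusps is used in an essential way, and we make
no assertion about $\cM_{g,n}$ for $n>0$.

Several ideas come from earlier work. Harmonic limits of almost invariant
vectors appear in Korevaar--Schoen \cite{KS}. The reduction to a Hausdorff
moment problem in Section~\ref{sec:planar} follows the method of
Budzinski--Louf \cite{BL} and Budzinski \cite{Bud} for Markovian
triangulations. The $H^{1/2}$ norm in Section~\ref{sec:void} is the
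Velling--Kirillov metric, which Takhtajan--Teo \cite{TT} identified with the
curvature of the vertical tangent bundle. The vanishing of its distance is
due to Bauer--Bruveris--Harms--Michor \cite{BBHM}.
Proposition~\ref{prop:disc} is an analogue of the theorem of Gomes \cite{Gom}
on Virasoro modules of central charge zero. The cited results used in the
proof are stated in Appendix~\ref{app:cited}.

\section{Framed surfaces and exact identities}\label{sec:frames}
Hyperbolic surfaces are complete and oriented. A \emph{frame} on $X$ is a unit
tangent vector $v$. It determines a covering $\pi_v\colon\DD\to X$. We write
$\DD_R$ for the hyperbolic disc of radius $R$ about $0$, and regard
differentials as functions on frames. Framed surfaces converge when their deck
groups converge in the Chabauty topology. Those with injectivity radius
$\inj(v)\geq r$ form a compact set.

Let $\Delta\geq0$ be the Laplacian of $X$. Let $Q(X)$ be the space of
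square-integrable holomorphic quadratic differentials, with orthonormal basis
$(q_k)$. Put
\[
 w=\max\{1,1/\inj\},\qquad D=2(\Delta+2)^{-1},\qquad B=\sum_k|q_k|^2.
\]
No constant below depends on the genus.

\begin{lemma}[Bounds on one surface]\label{lem:surface}
Let $X$ have finite area.
\begin{enumerate}
\item[(a)] The functions $(\Delta+1)^{-1}w$, $B$, $DB$, and each covariant
derivative of $B$ and $DB$ are $O(w)$.
\item[(b)] If $\sigma$ is bounded and $(\Delta+1)|\sigma|\leq E$, where $E\geq0$,
then $\int w|\sigma|\leq C\int wE$.
\item[(c)] A quadratic differential $q\in L^2$ is within $C\|\dbar q\|$ of
$Q(X)$. A Beltrami differential $\nu\in L^2$ is the sum of a harmonic one and
$\dbar\xi$, where $\|\xi\|\leq C\|\nu\|$.
\end{enumerate}
The Bergman kernel of $Q(X)$ depends continuously on the framed surface.
If functions $u=O(w)$ converge locally along with the surfaces, so do the
functions $Du$.
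\end{lemma}
\begin{proof}
A disc of radius one in $\DD$ covers each point of $X$ at most $Cw$ times.
The mean value inequality gives $B\leq Cw$. On a collar of core length $\ell$,
the function $1/(\ell\cosh d)$, with $d$ the distance to the core, is comparable
to $w$ and has $\Delta\geq0$. The same holds for the height function in a cusp.
Cut these functions off where they are of order one, sum them, and add a large
constant. The result $\tilde w\asymp w$ satisfies
$(\Delta+1)\tilde w\geq\tilde w/2$. This and interior elliptic estimates in
$\DD$ prove (a). Part (b) follows from $|\sigma|\leq(\Delta+1)^{-1}E$ and the
symmetry of the resolvent. Part (c) is the Bochner--Kodaira estimate in
curvature $-1$.

The Bergman kernel is a Poincar\'e series with terms $O(e^{-2d})$, so its tails
are uniformly small at thick points. At large distance the kernel of $D$ is
$o(1)$ times that of $(\Delta+1)^{-1}$. Thus (a) gives the last assertion.
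\end{proof}

Suppose that a conformal metric $h'$ on a closed surface has curvature
$K'=-1+O(\delta)$, with $\delta$ small, and that $K'=-1$ outside a set of bounded
area and bounded $w$. The hyperbolic metric $e^{2\sigma}h'$ satisfies
$\Delta\sigma+1-e^{-2\sigma}=-(K'+1)e^{-2\sigma}$. The maximum principle and (b) give
\begin{equation}\label{eq:sigma}
 \sup|\sigma|+\int w|\sigma|\leq C\delta.
\end{equation}

Let $\cP$ be the space of framed surfaces over a moduli space of finite-area
surfaces. Its measure $m$ is WP measure times area times normalized angle.
The group $\PSL$ acts by moving the frame and preserves $m$. Let $Z_1$ be its
generator of type $(1,0)$, which acts as covariant differentiation along the
surface. Harmonic Beltrami differentials and the Chern connection define
horizontal lifts to $\cP$, and these preserve the measure on the fibers.

Choose WP normal holomorphic coordinates at $X$. Let $E_k$ be the horizontal
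lifts of the coordinate fields, and $q_k$ the dual differentials. Over $X$,
the standard structure equations \cite{Sch,Wol86} are
\begin{equation}\label{eq:structure}
 \bar Z_1q_k=\bar E_jq_k=0,\qquad [Z_1,E_k]=0,\qquad
 [\bar Z_1,E_k]=\kappa\,\bar q_kZ_1,
\end{equation}
with a numerical constant $\kappa$. Moreover $[E_j,\bar E_k]$ is vertical. Up to
numerical factors, it rotates the frame at speed $D(\bar q_jq_k)$ and moves
its base point by the Hamiltonian field of this function.

Let $\eta$ be a smooth radial function on $\DD$, equal to $0$ near the origin and
to $1$ near $S^1$. For $n\geq2$, put $\nu_n=\dbar(\eta z^{1-n}\partial_z)$. Let $Z_n$
be the horizontal field of type $(1,0)$ over the class of $\pi_{v*}\nu_n$.
Pairing with $\nu_n$ extracts a Taylor coefficient. Hence, up to numerical
factors which we suppress,
\begin{equation}\label{eq:Zn}
 Z_n=\sum_k(Z_1^{n-2}q_k)E_k.
\end{equation}
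In particular, $Z_2f$ is the value at $v$ of the quadratic differential
$\partial f$.

\begin{lemma}[Divergence and commutators]\label{lem:div}
For $n\geq2$, $\dv Z_n$ is a constant multiple of $Z_1^nDB$. For $n\geq1$,
$[\bar Z_n,Z_n]$ is a combination of the rotation field and the fields
$Z_j,\bar Z_j$ with $j\leq n$. As $\inj(v)\to\infty$, the coefficient of the
rotation is at most $Cn+o(1)$ in absolute value, while $\dv Z_n$ and all the
other coefficients tend to zero.
\end{lemma}
\begin{proof}
The quadratic differential $\dv Z_2=\sum_kE_kq_k$ is orthogonal to $Q(X)$,
because the coordinates are normal. By \eqref{eq:structure},
$\bar Z_1\dv Z_2=\kappa Z_1B$. In curvature $-1$, $\bar Z_1Z_1^2u$ is a nonzero
multiple of $Z_1(\Delta+2)u$, and $Z_1^2u$ is orthogonal to $Q(X)$.
Thus $\dv Z_2$ is a multiple of $Z_1^2DB$. Since $Z_1$ commutes with $E_k$,
we have $\dv Z_n=Z_1^{n-2}\dv Z_2$.

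The field $[\bar Z_1,Z_1]$ is a constant rotation. For $n\geq2$, equations
\eqref{eq:structure} express $\bar E_jZ_1^{n-2}q_k$ through the products
$(Z_1^aq_j)(Z_1^bq_k)$ with $a+b=n-4$. So the horizontal part of the commutator
has the stated form, and its coefficients are derivatives of the Bergman
kernel. The vertical part is given by $D|\mu_n|^2$ and its gradient, where
$\mu_n$ is the harmonic representative of $Z_n$. By Lemma~\ref{lem:surface},
all these quantities converge to their values on $\DD$. There $B$ is constant,
and rotational symmetry leaves only the rotation term. Finally
$|\mu_n|\leq Cn^3(1-|z|^2)^2|z|^{n-2}$ on $\DD$, and the kernel $D(0,z)$ is
integrable at $0$ and $O((1-|z|^2)^2)$ near $S^1$. Integration gives
$D|\mu_n|^2(0)\leq Cn^6n^{-5}$.
\end{proof}

We use the cutoff functions
$\chi_r=\prod_{\gamma\neq1}\vartheta\bigl(d(0,\gamma0)/r\bigr)$ on $\cP$, where
$\gamma$ runs over the deck group and $\vartheta$ increases smoothly from $0$ on
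$[0,1]$ to $1$ on $[2,\infty)$. Thus $\chi_r=1$ where $\inj\geq r$, and $\chi_r=0$
where $\inj\leq r/2$. The logarithmic derivative of the length of a loop is
bounded by the supremum of the harmonic differential along it. Hence
$|\nabla\chi_r|\leq C_r$, and
\begin{equation}\label{eq:cutoff}
 |Z_2\chi_r|\leq Cw\qquad(r\leq1).
\end{equation}

\section{Jacobian estimates}
Let $L\colon V\to V'$ and $S\colon V^*\to V'^*$ be linear maps of Euclidean
spaces of the same dimension. If $L^*S-I$ and $S^*S-I$ have trace norm at most
$1/2$, then $L$ and $L^{-1}$ are bounded and
\begin{equation}\label{eq:det}
 |\det L|=|\det L^*S|\,(\det S^*S)^{-1/2}\asymp1,
\end{equation}
independently of the dimension. Trace norms will be bounded in two ways.
The form $q\mapsto\int\sigma|q|^2$ on $Q(X)$ has trace norm at most
$\int B|\sigma|$. If $U\subset X$ has bounded diameter and bounded $w$, the
restriction $Q(X)\to C^1(U)$ has bounded nuclear norm, as one sees from Taylor
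series on boundedly many discs.

Fix $r,R>0$. For a Beltrami coefficient $\mu$ supported in $\DD_R$, let
$T_\mu(X,v)$ be $X$ with the complex structure $\chi_r(v)\pi_{v*}\mu$ and the frame
in the direction of $v$.

\begin{lemma}[Small deformations]\label{lem:small}
There is $\delta=\delta(r,R)>0$ such that, for $\|\mu\|_{C^3}\leq\delta$, the map
$T_\mu$ is a diffeomorphism of the space $\cP$ over $\cM_g$, with Jacobian
comparable to one.
\end{lemma}
\begin{proof}
Put $U=\pi_v(\DD_R)$ and $\mu'=\chi_r\pi_{v*}\mu$, and let $Y$ be the new surface.
Replacing $\dd z$ by $\dd z+\mu'\dd\bar z$ in the metric of $X$ gives a conformal
metric on $Y$ to which \eqref{eq:sigma} applies. Make the same replacement in
$q\in Q(X)$, and let $Sq$ be the projection of the result to $Q(Y)$. By
Lemma~\ref{lem:surface}(c), the correction has norm $O(\delta\|q\|_{C^1(U)})$.
Therefore $S^*S-I$ has trace norm $O(\delta)$.

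A horizontal vector with harmonic representative $\nu$ changes $\chi_r$ and
$\pi_v|_{\DD_R}$ by $O(\|\nu\|)$. Its image $L\nu\in T_Y\cM_g$ is thus represented
by $\nu$ outside $U$ and by $\nu+O(\delta\|\nu\|)$ on $U$. So $L^*S-I$ has trace norm
$O(\delta)$. The vertical component of the image is $O(\|\nu\|)$, by
Lemma~\ref{lem:surface}(c) and interior estimates. The three vertical
directions are preserved up to $O(\delta)$. Now \eqref{eq:det} bounds the
Jacobian. The map $T_\mu$ is proper and homotopic to the identity, so this local
diffeomorphism is a covering of degree one.
\end{proof}

Let $X_0$ be a stable curve of genus $g$ with one node, whose branches are
cusps $p,p'$. Each cusp has a canonical coordinate $z$, unique up to rotation,
in which the metric is $\rho^{-2}|\dd z/z|^2$ for $\rho=-\log|z|>\pi$. Let $X_t$ be
obtained by the plumbing $zz'=t=e^{-s+i\theta}$. This defines a map $\Pi$ from a
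punctured disc bundle over the space of such $X_0$ to the space of pairs
$(X,\gamma)$, where $\gamma$ is an oriented simple closed geodesic. Let $A$ and
$A'$ be the annuli $2\pi\leq\rho\leq4\pi$ at $p$ and $p'$. The \emph{neck} is the
annulus $2\pi\leq\rho\leq s-2\pi$ in $X_t$.

\begin{lemma}[Plumbing]\label{lem:plumb}
For a large universal $s_0$, the map $\Pi$ embeds $\{s\geq s_0\}$, and the image
contains all pairs with $\ell_\gamma\leq1/s_0$. On this set
$\ell_\gamma\asymp1/s$, and WP measure is comparable to
$s^{-3}\,\dd s\,\dd\theta\,\dd X_0$. The vector $e_\gamma=s^{3/2}t\partial_t$ is
represented by a Beltrami differential of bounded norm supported in the neck.
\end{lemma}
\begin{proof}
As in \cite{Wol90}, give the neck the hyperbolic metric
$(\pi/s)^2\sin^{-2}(\pi\rho/s)|\dd z/z|^2$, and interpolate with the metric of
$X_0$ on $A\cup A'$. The curvature error is $O(s^{-2})$, so \eqref{eq:sigma} holds
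with $\delta=s^{-2}$. In particular $\ell_\gamma\sim2\pi^2/s$. The vector
$t\partial_t$ is represented by a rotationally symmetric differential of size
$O(1/s)$ on the middle half of the neck, which has area $O(1/s)$.

Let $\nu$ be harmonic on $X_0$, and let $\xi$ be the velocity of the canonical
coordinates. The Lie derivative of the metric along $\xi$ is the variation of
the metric, which is the traceless tensor given by $\nu$. After subtraction of
a rotation, Korn's inequality bounds $\xi$ on $A\cup A'$ by $C\|\nu\|$. Subtract
from $\nu$ the $\dbar$ of a cutoff of $\xi$. The result vanishes for $\rho>4\pi$,
has norm $O(\|\nu\|)$, and represents $\dd\Pi$ of a lift of $\nu$.

For $q\in Q(X_0)$, cut off $q$ on each side between $\rho=s/2-1$ and $\rho=s/2$, and
project to $Q(X_t)$. In a cusp, $q=\sum_{k\geq1}a_kz^k(\dd z/z)^2$ with
$|a_k|\leq Ce^{2\pi k}\|q\|$. Hence the error of the projection has exponentially
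small nuclear norm. The neck metric is $1+O(\rho^2/s^2)$ times the cusp metric
for $\rho\leq s/2$. For the remaining direction, cut off $s^{-3/2}(\dd z/z)^2$ on
$A\cup A'$ and project. This covector has norm comparable to one, and pairs with
$e_\gamma$ to a nonzero constant plus $o(1)$. All its inner products and pairings
with the tangential directions are $o(1)$, as are the pairings of $e_\gamma$ with
the tangential covectors. After the normal direction is rescaled by bounded
factors, \eqref{eq:det} applies. This proves the assertion on measures.

The comparison of metrics shows that $\Pi$ is proper over a set
$\{\ell_\gamma<\ell_0\}$, with $\ell_0$ universal. It is therefore a covering there.
For each topological type of $\gamma$, every component of the preimage meets the
connected set where $s$ is very large. The fundamental group of that set maps
onto the stabilizer of $\gamma$, so the degree is one.
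\end{proof}

\begin{lemma}[Filling a cusp]\label{lem:fill}
Let $X_1$ be hyperbolic of finite area, and let $X_0=X_1\setminus\{p'\}$. Where
$\inj_{X_1}(p')\geq r$, the WP measure of $X_0$ is comparable to the product of
the WP measure of $X_1$ and the area measure of $p'$, with constants depending
only on $r$.
\end{lemma}
\begin{proof}
Assume $r\leq1$, and write the metric of $X_0$ as $e^{2\sigma}$ times that of
$X_1$. By the Schwarz lemma, $\sigma\geq0$, and near $p'$ it is bounded by the
corresponding function for the punctured disc of radius $r$. Away from $p'$ we
have $\Delta\sigma\leq-2\sigma$. So outside the disc of radius $r/2$, both
$\sup\sigma$ and $\int w\sigma$ are bounded. The norm of $X_0$ on
$Q(X_1)\subset Q(X_0)$ is given by $\int e^{-2\sigma}|q|^2$. This form is bounded
below, by the maximum principle on the disc, and differs from the identity by
a form of bounded trace norm. Its determinant is thus comparable to one.

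The vector moving $p'$ at unit speed has bounded norm, since it is represented
on an annulus about $p'$. Its norm is also bounded below. Indeed, cutting off
$\dd z^2/z$ and correcting by Lemma~\ref{lem:surface}(c) on $X_1$ gives a covector
of bounded norm with residue one. The lemma follows.
\end{proof}

\section{Almost pluriharmonic functions}\label{sec:apriori}
For a real function $f$ on $\cM_g$, put $\phi=\partial f$, regarded as a function
on $\cP$.

\begin{proposition}[A priori estimates]\label{prop:apriori}
Let $f\in C_c^\infty(\cM_g)$ satisfy $\int|\phi|^2\dd m=1$ and
$\|\partial\dbar f\|_{L^2}\leq1$. Then, for a universal $r_0>0$ and every $r>0$,
\begin{gather}
 \int_{\cM_g}\sum_\gamma\frac1{\ell_\gamma}
 \left(|e_\gamma f|^2+\int_{A\cup A'}|\phi|^2\right)\leq C,\label{eq:hardy}\\
 \int_{\inj\geq r_0}|\phi|^2\dd m\geq\frac12,\label{eq:thick}\\
 \int_{\inj\geq r}|\nabla\phi|^2\dd m\leq C_r.\label{eq:bochner}
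\end{gather}
The sum is over the pairs $(X,\gamma)$ in $\Pi\{s\geq s_0\}$, and $\nabla$ is the
full gradient on $\cP$.
\end{proposition}
\begin{proof}
Let $u$ be a function on $[s_0,\infty)\times S^1$ vanishing for large $s$. With
the flat metric and measure,
\begin{equation}\label{eq:cylinder}
 \int s^{a-2}|u|^2\leq C\int s^a|\dbar u|^2+C\int_{s\leq s_0+1}|u|^2,
 \qquad a=0,3.
\end{equation}
For the zero Fourier mode this is Hardy's inequality. A nonzero mode satisfies
an equation $u_k'+ku_k=h_k$, which we integrate from the left for $k>0$ and from
infinity for $k<0$.

Apply \eqref{eq:cylinder} on each plumbing disc, first with $a=3$ and
$u=t\partial_tf$. Then apply it with $a=0$ and $u$ the coefficient of $\phi$ at a
fixed point of $A\cup A'$, and integrate over that point. In both cases the
first term on the right is at most
$C\int s^{-3}\|\nabla_{\bar e_\gamma}\phi\|^2$. Distinct geodesics have disjoint
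necks, by the collar lemma. Bessel's inequality therefore gives
$\sum_\gamma\|\nabla_{\bar e_\gamma}\phi\|^2\leq C|\partial\dbar f|^2$. The boundary
terms are bounded by $C\int|\phi|^2\dd m$. Integration over $X_0$ and
Lemma~\ref{lem:plumb} prove \eqref{eq:hardy}.

On a neck, the zero Laurent mode of $\phi$ has norm comparable to $|e_\gamma f|$.
The other modes decay exponentially in $\rho$ away from $A\cup A'$. Only necks
with $\ell_\gamma\leq2r$ meet $\{\inj\leq r\}$. By \eqref{eq:hardy}, the integral of
$|\phi|^2$ over this set tends to zero with $r$, uniformly in $f$ and $g$. This
proves \eqref{eq:thick}.

For $\psi=\chi_r\phi$, integration by parts gives
\[
 \int\sum_k\bigl(|E_k\psi|^2-|\bar E_k\psi|^2\bigr)\dd m
 =\int\bar\psi\sum_k[E_k,\bar E_k]\psi\,\dd m.
\]
The vertical field on the right is bounded on the support of $\chi_r$, by
Lemma~\ref{lem:surface}(a). Vertical derivatives of $\phi$ are bounded in $L^2$
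by Cauchy's estimates. Finally $\int\sum_k|\bar E_k\phi|^2\dd m$ is a constant
multiple of $\|\partial\dbar f\|^2$. This proves \eqref{eq:bochner}.
\end{proof}

\section{The large-genus limit}\label{sec:limit}
From now on, suppose that the lower bound in Theorem~\ref{thm:main} fails.
An eigenfunction satisfies $\|\Delta_{\WP}f\|^2=\lambda\|\nabla f\|^2$. By
\cite{JMMV}, it can be approximated in the graph norm by compactly supported
functions. For these, $\|\partial\dbar f\|$ is a numerical multiple of
$\|\Delta_{\WP}f\|$. We obtain genera $g_i\to\infty$ and real functions
$f_i\in C_c^\infty(\cM_{g_i})$ with
\begin{equation}\label{eq:sequence}
 \int|\partial f_i|^2\dd m=1,\qquad\|\partial\dbar f_i\|_{L^2}\longrightarrow0.
\end{equation}

\subsection{The limiting function}
The differentials $\partial f_i$ may concentrate on very small sets. Following
Maharam \cite{Mah}, we add a scale variable. Fix a nonprincipal ultrafilter.
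Given measure spaces $(A_i,m_i)$, form the ultraproduct of $A_i\times(0,\infty)$,
with the Loeb measure $M$ \cite{Loeb} of the measures
$m_i\otimes2c^{-3}\dd c$. At a point $(a_i,c_i)$, replace $f_i$ by $c_if_i$ and take
limits along the ultrafilter.

For a function $h_i$ on $A_i$, the set $\{|ch_i|>a\}$ has measure
$a^{-2}\|h_i\|_2^2$. If $h_i$ is bounded in $L^2$, its limit $h$ is therefore finite
almost everywhere and has $\sigma$-finite support. For $\Psi\geq0$ with
$\sigma$-finite support, homogeneous of degree two in the scale, put
\[
 \int\Psi=M\{\Psi>1\}.
\]
This is an ordinary integral: if $N$ is homogeneous of degree two and positive
where $\Psi$ is, then $\int\Psi=\int_{\{N>1\}}(\Psi/N)\,\dd M$, by the scaling of $M$.
We have $\int|h|^2=\lim\|h_i\|_2^2$. Changes of variables on the $A_i$ with
bounded Jacobians pass to the limit.

Let $\mathbf P$ be the part of the ultraproduct of the spaces $\cP$ on which
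$\lim\inj(v_i)>0$. Each of its points has a limiting framed surface $(X,v)$.
Invariance under $\PSL$ gives the mass transport identity
\begin{equation}\label{eq:mtp}
 \int\!\!\int_{T^1X}\Psi(v,v')\,\dd v'=\int\!\!\int_{T^1X}\Psi(v',v)\,\dd v'.
\end{equation}

A sequence of smooth paths of maps $S_\tau\colon A_i\to\cP$, $0\leq\tau\leq1$, is
\emph{admissible} if the following hold uniformly in $i$ and $\tau$:
\begin{enumerate}
\item the image lies in some set $\{\inj\geq r\}$, and $(S_\tau)_*m_i\leq Cm$;
\item the velocity consists of a bounded motion of the frame and a Beltrami
differential supported within bounded distance of the frame, each of whose
derivatives is bounded.
\end{enumerate}
On thick parts, the paths $T_{\tau\mu}$, the action of $\PSL$, the flows of the
real and imaginary parts of $Z_n$, and twists along nearby geodesics of bounded
length are admissible. So are motions in the plumbing discs over a bounded
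range of $s$, with a frame chosen over $A$. For a flow with generator $V$, the
change of variables formula gives
\begin{equation}\label{eq:ibp}
 \int(Vh+h\dv V)=0
\end{equation}
when $h$ is supported in a thick part and is absolutely continuous along the
flow, and $h,Vh$ are integrable.

Let $\cJ(X)$ be the set of smooth complex structures that agree with that of
$X$ outside a compact set. It is a convex set of Beltrami coefficients. The
limit of an admissible path is a path in $\cJ(X)$.

\begin{proposition}[Holomorphic limit]\label{prop:limit}
To almost every point of $\mathbf P$ is attached a function $F$ on $\cJ(X)$,
defined up to an additive constant. It is continuous and holomorphic on the
coefficients supported in any given compact set, and has the following
properties.
\begin{enumerate}
\item[(a)] At each point of $\cJ(X)$, $\dd F$ is a holomorphic quadratic
differential $\phi$. At $X$ it is the limit of $\partial f_i$. In particular $F$
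is invariant under compactly supported isotopies.
\item[(b)] For an admissible path, the functions attached to $S_0$ and $S_\tau$
almost everywhere coincide on $\cJ(X)$, up to a constant.
\item[(c)] Given $r,R$, there are $k,\delta'$ for which the following holds on
$\{\inj\geq r\}$. Let $\phi^*$ be the supremum of $|\phi|$ over $\pi_v(\DD_R)$ and over
all deformations $\pi_{v*}\mu$, with $\mu$ supported in $\DD_R$ and
$\|\mu\|_{C^k}\leq\delta'$. Then $\phi^*$ is an increasing limit of functions
bounded by $C\int|\phi\circ S|\,\dd S$. Here $\dd S$ is a probability measure on
endpoints of admissible paths from the identity, whose densities and
velocities are uniformly bounded. In particular $\int_{\inj\geq r}\phi^{*2}<\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $\mu_j$ supported in $\DD_{R+1}$, with $\sum\|\mu_j\|_{C^3}\leq\delta(r,R+1)$,
such that each smooth $\mu$ supported in $\DD_R$ equals $\sum z_j\mu_j$ with
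$\sum|z_j|\leq C\|\mu\|_{C^k}$. Rescaled Fourier modes times a cutoff have this
property for a large $k$. For $|z_j|\leq1$, put $T_z=T_{\sum z_j\mu_j}$ and
$\Phi(z)=\lim(f_i\circ T_z-f_i)$.

By Lemma~\ref{lem:small} and \eqref{eq:bochner}, $\Phi$ and its first derivatives
are Lipschitz functions with values in $L^2$, and these derivatives are given
by the limits of $\partial f_i$. Green's formula on complex lines and
\eqref{eq:sequence} show that $\Phi$ is pluriharmonic. Thus
\begin{equation}\label{eq:poisson}
 \Phi(z)=\int_{(S^1)^{\mathbb N}}\Phi(\zeta)
 \prod_j\frac{1-|z_j|^2}{|\zeta_j-z_j|^2}\,\dd\zeta.
\end{equation}
The kernel is bounded for $\sum|z_j|\leq1/2$. Choose a jointly measurable version
of $\Phi$ on the torus. Its mixed Fourier coefficients vanish almost everywhere.
Hence \eqref{eq:poisson} defines, almost everywhere, a bounded pluriharmonic
function on this ball. Write it as $2\operatorname{Re}F$. This constructs the
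germ of $F$. The Poisson formula in finitely many variables, applied to $\dd F$,
and the mean value inequality on the surface give (c).

Let $S_\tau$ be admissible, and put
$\Phi_\tau(\mu)=\lim(f_i\circ T_\mu S_\tau-f_i\circ S_0)$. For fixed small $\mu$ the
path $T_\mu S_\tau$ is admissible. By \eqref{eq:bochner}, $\dd\Phi_\tau$ is Lipschitz
in $\tau$ with values in $L^2$. By \eqref{eq:poisson}, it has a version that is
jointly continuous in $(\tau,\mu)$. Also
$\Phi_{\tau'}(\mu)-\Phi_\tau(\mu)$ equals $\dd\Phi_\tau(\mu)$ applied to the change of
complex structure, up to $O(|\tau'-\tau|^2)$ in $L^2$. Sum over fine partitions,
first for a countable dense set of $\mu$ and then for all $\mu$ by continuity.
The resulting identity says that $\Phi_\tau$, regarded as a function on a subset
of $\cJ(X)$, does not depend on $\tau$. So the germs are analytic continuations
of one another.

Finite compositions of the maps $T_\mu$, with $\mu,r,R$ in countable dense sets,
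approximate any segment in $\cJ(X)$. Along a segment, the radii of the germs
are bounded below for each fixed compact support. The germ therefore continues
along every path, and convexity gives a single function $F$. Property (a) holds
at the points just used, and hence everywhere by continuity.
\end{proof}

We call the points of $\cJ(X)$ reached by these countably many compositions
\emph{generic}. They are dense. An almost everywhere statement on $\mathbf P$
holds, almost everywhere, at all generic points. We discard the invariant set
on which $F$ is constant. By \eqref{eq:thick},
\begin{equation}\label{eq:nonzero}
 \tfrac12\leq\int|\phi|^2\leq1.
\end{equation}

\begin{lemma}[Cusps and second derivatives]\label{lem:second}
Almost everywhere, $X$ has no cusps and has infinite area. Let $\Theta$ be the
supremum of $|\partial_\mu\phi(v)|$, computed in a fixed normal coordinate, over
compactly supported $\mu$ with $\|\mu\|_{L^2}\leq1$ that vanish within distance one
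of $v$. Then $\int_{\inj\geq r}\Theta^2<\infty$.
\end{lemma}
\begin{proof}
A cusp of $X$ is a limit of necks with $\ell_\gamma\to0$. By \eqref{eq:hardy},
$\phi$ vanishes on the corresponding annulus $A$, and hence on $X$. The same holds
at all generic points, so $F$ would be constant. Since $g_i\to\infty$, $X$ is not
compact, and its area is infinite.

For a second frame $v'$ within a fixed distance of $v$, let $Z_2'$ be the field
$Z_2$ at $v'$, lifted horizontally to both frames. Its flows have Jacobian
$1+O(\tau)$. Difference quotients, Fatou's lemma and \eqref{eq:bochner} give
\[
 \int_{\inj\geq r}\int_{T^1X}|Z_2'\phi(v)|^2\,\dd v'\leq C_r,
\]
since the bound does not depend on the distance. The horizontal derivative of
$\phi(v)$ in the direction $\mu$ is $\int\mu(v')Z_2'\phi(v)\,\dd v'$. It differs from
$\partial_\mu\phi(v)$ by the Lie derivative along the field $\xi$ of
Lemma~\ref{lem:surface}(c). Near $v$, this field and its gradient are
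$O(\|\mu\|_{L^2})$. The difference is thus $O(\phi^*\|\mu\|_{L^2})$.
\end{proof}

\subsection{Extension to nodal surfaces}
Pinch finitely many disjoint, nonisotopic, essential simple curves on a surface
in $\cJ(X)$. A \emph{local family} is a finite-dimensional deformation of the
result by compactly supported Beltrami parameters and one plumbing parameter at
each node. Its smooth members define points of $\cJ(X)$, up to compactly
supported isotopies and Dehn twists. Let $\cJ_\gamma$ be the connected set of
nodal surfaces obtained by pinching only $\gamma$.

\begin{proposition}[Extension]\label{prop:extension}
Almost everywhere, $F$ is invariant under all Dehn twists and extends
holomorphically to every local family.
\end{proposition}
\begin{proof}
A generic point with $\ell_\gamma$ small lies on a limit of the plumbing discs of
Lemma~\ref{lem:plumb}. A full turn of $t$ is a closed admissible path. By
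Proposition~\ref{prop:limit}(b), the Dehn twist changes $F$ by a constant. By
\eqref{eq:hardy}, the holomorphic function $t\partial_tF$ satisfies
$\int s|t\partial_tF|^2\dd s\,\dd\theta<\infty$ on almost every disc. It therefore
vanishes at $t=0$. The constant is zero, and $F$ extends across the center of
the disc.

Let smooth members $Y_j$ of a local family converge to a surface $X_0$ with one
node. Replace them by generic points so close that the values of $F$ change by
$o(1)$. By \eqref{eq:sigma}, the plumbing coordinates on $Y_j$ converge, along a
subsequence, to canonical cusp coordinates on $X_0$. Hence the circles
$s=s_0$ in the discs through $Y_j$ converge to a compact family of smooth
surfaces, and the centers converge to $X_0$. The maximum principle bounds
$F(Y_j)$. Thus $F$ is locally bounded near the surfaces with one node. The
extension theorems of Riemann and Hartogs complete the proof.
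\end{proof}

Let $\mathbf N$ be the ultraproduct of the plumbing data with $s_0\leq s\leq2s_0$,
with a direction chosen at each of $p,p'$. Again we keep only the points where
$F$ is nonconstant. On the plumbing disc of a point of $\mathbf N$, write
\begin{equation}\label{eq:expansion}
 \phi=\sum_{j,k\geq0}a_{jk}z^jz'^k\,(\dd z/z)^2,\qquad a_{00}=0.
\end{equation}
We shall use three facts.

(N1) By Cauchy's formula on $A$ and on a circle $|t|=\mathrm{const}$, each $a_{jk}$
is square integrable on $\mathbf N$. Its derivatives along the flows in (N3) are
bounded by averages of $\phi^*$.

(N2) An identity between derivatives of $F$ that holds almost everywhere on
$\mathbf N$ holds on the whole of $\cJ_\gamma$. Indeed, the preceding proof shows
that centers of discs through generic points are dense.

(N3) Suppose that the component of $X_0$ containing $p'$ has infinite area. Fill
$p'$, and call the resulting hyperbolic surface $X_1$. In the approximating
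surfaces, the injectivity radius at $p'$ does not tend to zero, since otherwise
$X$ would have a cusp. The direction at $p'$ is a frame on $X_1$. Let $\int'$ be
the integral on this part of $\mathbf N$ defined by the product measure of
Lemma~\ref{lem:fill}. It is comparable to $\int$ where $\inj(p')\geq r$. The action
of $\PSL$, the flows of the $Z_n$, and the twist flows, all taken on $X_1$, have
velocities supported within bounded distance of $A'$. They lift, as in the proof
of Lemma~\ref{lem:plumb}, to admissible paths, with no rotation added at $p$.
Thus $F$ is carried along by these flows, and \eqref{eq:mtp} and \eqref{eq:ibp}
hold for $\int'$ on $X_1$.

\section{Points of large injectivity radius}\label{sec:void}
On $\DD$, the real field $aZ_n+\bar a\bar Z_n$ changes the uniformizing coordinate
with velocity
\begin{equation}\label{eq:velocity}
 a\eta z^{1-n}-\bar az^{n+1}.
\end{equation}
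Its restriction to $S^1$ is a vector field of frequency $n$. Thus a real
trigonometric vector field $\xi$ on $S^1$ defines a real field $Z_\xi$ on $\cP$,
the constant field giving the rotation.

\begin{lemma}[Short paths]\label{lem:sweep}
Let $h\in\PSL$ and $\alpha>0$. There is $R$ such that, for all $k$ and
$\delta>0$, one can find a path $\xi_\tau$ of trigonometric vector fields of bounded
degree with $\int_0^1\|\xi_\tau\|_{H^{1/2}}\dd\tau\leq\alpha$ and the following
property. Let $T$ be the time-one map of $Z_{\xi_\tau}$. If $\inj(v)$ is large
enough, then, up to a compactly supported isotopy, $T(X,v)$ is obtained from
$(X,vh)$ by a deformation supported in $\pi_v(\DD_R)$ of $C^k$ norm at most
$\delta$, and a displacement of the frame by at most $\delta$.
\end{lemma}
\begin{proof}
By \cite{BBHM}, a path in $\mathrm{Diff}(S^1)$ of length less than $\alpha$ joins
the identity to $h^{-1}$. Convolve its lift with a Poisson kernel and correct the
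endpoint linearly. We may then assume that the Fourier coefficients of the
velocity decay geometrically, uniformly in time. If $\dd\eta$ is supported close
enough to $S^1$, the corresponding series in the $\nu_n$ converges in $C^\infty$.

For $X=\DD$, this gives a path of compactly supported deformations. By
\eqref{eq:velocity}, the final uniformizing map equals $h^{-1}$ on $S^1$, and hence
near $S^1$. A compactly supported diffeomorphism therefore identifies the
endpoint with $(\DD,vh)$.

Now truncate the Fourier series and let $\inj(v)\to\infty$. In uniformizing
coordinates, the maps realizing the deformations are flows of fields with
bounded derivatives on compact sets. So the deformations have a common compact
support and are precompact in $C^\infty$. Each limit is the path just described.
This proves the lemma.
\end{proof}

\begin{proposition}[Holomorphic sections on the disc]\label{prop:disc}
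Let $\psi$ be a function of degree one on $\mathbf P$, or on $\mathbf N$ with the
integral $\int'$, supported where the framed surface is $\DD$. Suppose that,
along the flows of the $Z_n$, it is the value at the frame of a holomorphic
$k$-differential depending holomorphically on the deformation and invariant under
compactly supported isotopies. Suppose that its derivatives of order at most two
are square integrable. Then
\begin{equation}\label{eq:fisher}
 \|Z_n\psi\|^2\leq Ckn\|\psi\|^2.
\end{equation}
If $k\geq1$, then $\psi=0$.
\end{proposition}
\begin{proof}
We have $\bar Z_n\psi=0$ and $\dv Z_n=0$. Hence
$\|Z_n\psi\|^2=-\int\bar\psi\,[\bar Z_n,Z_n]\psi$, and Lemma~\ref{lem:div} gives
\eqref{eq:fisher}. The functions $Z_n\psi$ have distinct weights under rotation,
so they are orthogonal. Thus $\|Z_\xi\psi\|\leq C_k\|\xi\|_{H^{1/2}}\|\psi\|$. For
the map of Lemma~\ref{lem:sweep}, we obtain
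$\|\psi\circ T-\psi\|\leq C_k\alpha\|\psi\|$. Let the error in the endpoint tend to
zero, apply Fatou's lemma, and let $\alpha\to0$. Then $\psi(vh)=\psi(v)$ for all
$h\in\PSL$. For $k\geq1$, a rotation shows that $\psi=0$.
\end{proof}

The next result uses the same argument for a nonlinear weight.

\begin{proposition}[Integrability]\label{prop:integrable}
Suppose that the additive constant in $F$ has been fixed measurably and
homogeneously, compatibly with admissible paths, and that
\begin{equation}\label{eq:local-F}
 \int_{\inj\leq L}|F|^2<\infty\qquad\text{for every }L.
\end{equation}
Then $\int|F||\phi|<\infty$, and $\int_{\inj\geq r}|F|\phi^*<\infty$.
\end{proposition}
\begin{proof}
For $0\leq\epsilon\leq1$, put $H(\beta)=\sqrt{\beta^2+\epsilon^2}-\epsilon$ and
$\mathcal H(a,b)=b^2H(a/b)$. With a dot denoting $\beta\,\dd/\dd\beta$,
\begin{equation}\label{eq:H}
 H\leq\beta,\qquad H\leq\dot H\leq2H,\qquad\dot H\leq\ddot H\leq2\dot H.
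\end{equation}
The function $\mathcal H$ is convex in $a$, and $0\leq\partial_b\mathcal H\leq a$.
Apply Jensen's inequality to Proposition~\ref{prop:limit}(c). Replacing $F$ by
$F\circ S$ costs at most $|\phi\circ S||F\circ S-F|$, whose integral is bounded.
A change of variables gives
\begin{equation}\label{eq:maximal}
 \int_{\inj\geq r}\mathcal H(\phi^*,|F|)\leq C\int\mathcal H(|\phi|,|F|)+C,
\end{equation}
uniformly in $\epsilon$. The case $\epsilon=0$ reduces the second assertion to the
first.

Suppose that $\int|F||\phi|=\infty$. For $\epsilon>0$, put
\[
 \beta=|\phi/F|,\qquad\Psi=|F|^2H(\beta)(1-\vartheta(\beta))^2,\qquad N=\int\Psi.
\]
Then $N\leq1/(2\epsilon)$, and $N\to\infty$ as $\epsilon\to0$. The right side of
\eqref{eq:maximal} is $O(N+1)$. Since $H(\beta)/\beta$ increases,
\begin{equation}\label{eq:ratio}
 \int_{\inj\geq r}\Psi\,\phi^*/|\phi|\leq C(N+1).
\end{equation}
By \eqref{eq:local-F}, the integral of $\Psi\leq|F||\phi|$ over $\{\inj\leq L\}$ is
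bounded independently of $\epsilon$. The same is true over
$\{\inj\geq1,\ \phi^*\geq\delta|F|\}$ for each $\delta>0$.

Fix $n$, and put $Z=Z_n$ and $b=Z\phi/\phi$. Recall that $\bar ZF=\bar Z\phi=0$.
Where $\beta\leq1$, differentiation gives
\begin{align*}
 Z\Psi&=\tfrac12|F|^2\dot H\,b+O(\phi^{*2}),\\
 \bar ZZ\Psi&=\tfrac14|F|^2\ddot H\,|b|^2
 +\tfrac12|F|^2\dot H\,\frac{[\bar Z,Z]\phi}{\phi}+O(\phi^{*2}).
\end{align*}
The errors are the terms containing a derivative of $F$; they are bounded using
$|F|H\leq|\phi|$. Where $1\leq\beta\leq2$, all terms are $O(\phi^{*2})$. Apply
\eqref{eq:ibp} to $\bar Z$ and $\chi_L^2Z\Psi$. The derivative of the cutoff
contributes at most $C_L$, by \eqref{eq:local-F}. Lemma~\ref{lem:div},
\eqref{eq:H} and \eqref{eq:ratio} give
\[
 \int\chi_L^2\Psi|b|^2\leq(Cn+o_L(1))N+C_{L,n}.
\]
Put $u=\chi_L\sqrt\Psi$. In the rest of the proof, $o(1)$ refers to
$\epsilon\to0$ followed by $L\to\infty$. We have $\|u\|^2=(1+o(1))N$ and
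$\|Z_nu\|^2\leq(Cn+o(1))N$. The function $u$ is invariant under rotation, so
its derivatives of different frequencies are orthogonal. A fixed map $T$ from
Lemma~\ref{lem:sweep} has Jacobian $1+o(1)$ along all trajectories meeting the
support of $u$. Therefore
\begin{equation}\label{eq:almost-invariant}
 \|u\circ T-u\|\leq(C\alpha+o(1))\|u\|.
\end{equation}

Consider the probability with density $u^2/\|u\|^2$. By \eqref{eq:ratio}, for each
fixed choice of $\phi^*$, the ratio $\phi^*/|\phi|$ has bounded mean. We have also
seen that $\phi^*/|F|\to0$ and $\inj\to\infty$ in probability as $\epsilon\to0$.
Choose $K$ so that $|\phi|\leq K|\phi(v)|$ on $\pi_v(\DD_1)$ with probability at
least $3/4$. No nonzero holomorphic quadratic differential has constant norm on
a disc. By Montel's theorem, there are $h_1,\ldots,h_J\in\PSL$ and $\delta>0$ such
that this bound implies
\begin{equation}\label{eq:nonconstant}
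 \max_j\Bigl|\,|\phi(vh_j)/\phi(v)|-1\Bigr|>\delta.
\end{equation}

Choose maps $T_j$ for the $h_j$, with $\alpha$ small in terms of $J$ and $\delta$.
By \eqref{eq:almost-invariant}, each $u\circ T_j/u$ is close to one with
probability close to one. If the errors in the endpoints are small enough, then
$|F\circ T_j-F|\leq C\phi^*$, so $F\circ T_j/F\to1$. Since $1\leq\dot H/H\leq2$, the
ratios $|\phi\circ T_j/\phi|$ are also close to one. Finally Cauchy's estimates
bound $|\phi\circ T_j-\phi(vh_j)|$ by an arbitrarily small multiple of $\phi^*$;
here we use that $R$ is fixed before the error in the endpoint is chosen. Thus
\eqref{eq:nonconstant} fails with probability at least $3/4$, a contradiction.
\end{proof}

\section{The planar recursion}\label{sec:planar}
Put $k(u)=(1+e^{-u/2})^{-1}$. Mirzakhani's function is
\[
 \mathcal D(x,y,z)=\int_{-x}^xk(u-y-z)\,\dd u.
\]

\begin{lemma}[No positive solution]\label{lem:quadratic}
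No nonzero, nonnegative, locally integrable function $W$ on $(0,\infty)$ satisfies
\begin{equation}\label{eq:quadratic}
 W(x)=\frac12\iint\mathcal D(x,y,z)W(y)W(z)\,\dd y\,\dd z.
\end{equation}
\end{lemma}
\begin{proof}
Let $\widehat W$ be the Laplace transform of a solution, with abscissa of
convergence $s_*$. Finiteness of \eqref{eq:quadratic} gives
$\widehat W(1/2)<\infty$. The function $W$ is positive and increasing, and $W(0)=0$.
In particular $s_*\geq0$. Put $U=e^{-x/2}W$. Since
$\mathcal D\geq ce^{(x-y-z)/2}$ for $y+z\geq x\geq1$,
\[
 U(x)\geq c\int_x^\infty U*U\geq c\,\widehat W(1/2)\int_x^\infty U.
\]
The tail of $U$ therefore decays exponentially, and $s_*<1/2$.

Put $P(x)=\frac12\int_0^\infty k(x-t)(W*W)(t)\,\dd t$ for $x\in\mathbb R$. Then
$W'(x)=P(x)+P(-x)$, and $P(-x)=O(e^{-x/2})$. For $0<s<1/2$,
\[
 \int_{\mathbb R}k(u)e^{-su}\,\dd u=\frac1{\mathsf y(s)},\qquad
 \mathsf y(s)=\frac{\sin2\pi s}{2\pi}.
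\]
Consequently, for $s_*<s<1/2$,
\[
 s\widehat W=\frac{\widehat W^2}{2\mathsf y}-R,\qquad
 R(s)=2\int_0^\infty P(-x)\sinh(sx)\,\dd x>0.
\]
The positive root is
$\widehat W=\mathsf y\bigl(s+\sqrt{s^2+2R/\mathsf y}\,\bigr)$. This expression is
analytic on $(0,1/2)$. By Landau's theorem, the transform of a nonnegative
function is singular at its abscissa, so $s_*=0$. But the expression tends to
zero with $s$, whereas $\widehat W$ is positive and decreasing.
\end{proof}

Let $\mathbb P$ be a finite $\PSL$-invariant measure on framed hyperbolic surfaces.
For $n\geq3$, define a measure $I_n$ on the moduli space of spheres with $n$
labelled geodesic boundary components by
\[
 I_n(h)=\int\sum_{Y\ni v}\frac{h(Y)}{\operatorname{Area}(Y)}\,\dd\mathbb P.
\]
The sum is over embedded subsurfaces of this type. The measure is locally finite,
since a point lies in boundedly many $Y$ of bounded geometry. We call $\mathbb P$
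\emph{twist invariant} if each $I_n$, lifted to Teichm\"uller space, is invariant
under all Fenchel--Nielsen twist flows.

\begin{proposition}[Planar surfaces]\label{prop:planar}
A finite, $\PSL$-invariant, twist invariant measure carried by planar surfaces
without cusps is carried by $\DD$.
\end{proposition}
\begin{proof}
Remove $\DD$, and suppose that the remaining measure is nonzero. Hyperbolic
cylinders have measure zero, by Poincar\'e recurrence. Every other surface
contains a pair of pants, so $I_3\neq0$. It also contains a geodesic segment with
a transverse self-intersection. By Moore's theorem, a set invariant under the
geodesic flow is essentially $\PSL$-invariant. The ergodic theorem shows that
almost every geodesic contains, at arbitrarily late times, self-intersecting
segments with bounded length and angle bounded below. Every ray asymptotic to
it has a self-intersection. Thus almost no ray perpendicular to a simple closed
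geodesic is simple. The proof of the McShane--Mirzakhani identity \cite{Mir07}
then gives, on either side of a simple closed geodesic of length $x$,
\begin{equation}\label{eq:mcshane}
 x=\sum\mathcal D(x,y,z),
\end{equation}
where the sum is over the embedded pairs of pants adjacent to that side.

The twist fields preserve WP measure and span the directions with fixed
boundary lengths. Hence $I_n$ is the product of WP measure and a symmetric
Radon measure $\Lambda_n$ on the boundary lengths. Apply \eqref{eq:mcshane} outside
the first boundary component of $Y$. By mass transport, we may count a pair
consisting of $Y$ and a pair of pants through their union. Mirzakhani's
integration formula on the union gives
\[
 \Lambda_n(\dd x,\cdot)=\frac{\dd x}2\iint\mathcal D(x,y,z)\Lambda_{n+1}(\dd y,\dd z,\cdot).
\]
For a function $h\geq0$ of $n\geq3$ variables, put $\Lambda(h)=\int h\,\dd\Lambda_n$ and
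$\mathcal Kh(y,z,\cdot)=\frac12\int\mathcal D(x,y,z)h(x,\cdot)\,\dd x$. The last
identity reads $\Lambda(\mathcal Kh)=\Lambda(h)$.

For $x'\in[x+1,x+2]$ and bounded $u$, we have $\mathcal D(x,x',u)\geq c\min\{x,1\}$
and $\mathcal D(x,y,z)\leq C\min\{x,1\}\mathcal D(x',y,z)$. So for each
$0\leq\psi\in C_c(0,\infty)$ there is a constant $C_\psi$, independent of $h$, with
\[
 h':=C_\psi\mathcal K^2h-\mathcal Kh\otimes\psi\geq0,
\]
after the variables are suitably ordered. Choose a compactly supported
continuous $h_0\geq0$ of three variables with $\Lambda(h_0\otimes\psi)>0$ for some
$\psi$. Define a functional on polynomials in symbols $[\psi]$ by
\[
 [\psi_1]\cdots[\psi_l]\longmapsto\Lambda(h_0\otimes\psi_1\otimes\cdots\otimes\psi_l).
\]
Multiplication by $C_\psi-[\psi]$ has the effect of replacing $h_0$ by $h_0'$. By
induction, the functional is nonnegative on all products of factors $[\psi]$ and
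$C_\psi-[\psi]$. Let $\psi$ run over the positive elements of a countable dense
rational vector lattice. Hausdorff's moment theorem represents the functional
by a finite measure on $\prod_\psi[0,C_\psi]$. The symbols are almost surely
additive, so this is a measure on Radon measures $W$, and $W\neq0$ on a set of
positive measure. By symmetry of $\Lambda_n$, the difference
$W(\psi)-(W\otimes W)(\mathcal K\psi)$ is orthogonal to every polynomial. Hence almost
every $W$ satisfies \eqref{eq:quadratic}, contrary to Lemma~\ref{lem:quadratic}.
\end{proof}

\section{Boundary values}\label{sec:boundary}
All statements in this section hold almost everywhere.

\begin{lemma}[No funnels]\label{lem:funnel}
The surface $X$ is not $\DD$ and has no funnel. In particular, it has infinite
topological type.
\end{lemma}
\begin{proof}
The first assertion is Proposition~\ref{prop:disc} for $\psi=\phi$. Suppose that
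$\gamma$ bounds a funnel on the side of $p'$, so that $X_1=\DD$. In a local family,
let $j$ be the order of vanishing of $\phi$ along the divisor swept out by this
side. The leading coefficient in $t$ is
\[
 \phi_j=\sum_ka_{jk}z'^{\,k-j-2}\,\dd z'^2.
\]
It is a meromorphic quadratic differential on $X_1$, with values in the $j$th
power of the cotangent line at $p'$. Let $k$ be least such that $a_{jk}$ is not
identically zero on $\cJ_\gamma$. We restrict to an invariant subset of
$\mathbf N$ on which $j,k$ are fixed. Then $\psi=a_{jk}$ is a holomorphic
$k$-differential in $p'$. By (N1) and (N3), Proposition~\ref{prop:disc} applies. If
$k\geq1$, it gives $\psi=0$.

If $k=0$, then \eqref{eq:fisher} gives $Z_n\psi=0$. By \eqref{eq:velocity},
$\bar Z_n$ acts on $\phi_j$ as the change of coordinate $z'^{\,n+1}\partial_{z'}$.
Thus $\bar Z_na_{jn}$ is a nonzero multiple of $(2n-j)\psi$. Choose $n\geq2$ with
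$2n\neq j$. By \eqref{eq:ibp},
\[
 \int'\bar\psi\,\bar Z_na_{jn}=-\int'\overline{Z_n\psi}\,a_{jn}=0.
\]
Again $\psi=0$. By (N2), this contradicts the choice of $k$.
\end{proof}

\begin{lemma}[Nonseparating nodes]\label{lem:nonsep}
If $\gamma$ does not separate $X$, then $F$ is constant on $\cJ_\gamma$.
\end{lemma}
\begin{proof}
Let $\bar X$ be the noncompact Riemann surface obtained by filling $p$ and $p'$,
so that $X_1=\bar X\setminus\{p\}$. Pushing a point around a loop is a product of
Dehn twists, and a collision of $p$ and $p'$ takes place in a local family. By
Proposition~\ref{prop:extension}, $F$ restricts to a holomorphic function of
$(p,p')\in\bar X\times\bar X$.

Put $u(p')=\partial_pF$, measured in the canonical coordinate of $X_1$ at $p$.
When $\inj(p')\geq r$, this coordinate is comparable to that of $X_0$, and
$|u|\asymp|a_{10}|$. By (N1), (N3) and \eqref{eq:mtp},
\begin{equation}\label{eq:fiber}
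 \int_{\{p'\in X_1:\ \inj(p')\geq r\}}|u(p')|^2\,\dd p'<\infty.
\end{equation}
Indeed, integrate the left side over the points of $\mathbf N$ with $p'$ in a
region of $X_1$ within bounded distance of the unit horocycle at $p$, and
exchange the two positions of $p'$. The mean value inequality shows that $u$
tends to zero at infinity in the thick part. The only cusp of $X_1$ is $p$, so
the maximum principle gives the same conclusion in the collars. Thus $u$ is a
holomorphic function on $\bar X$ vanishing at infinity, and $u=0$.

By (N2) and symmetry, $F$ depends only on $\bar X$. Its differential is then a
holomorphic quadratic differential on $\bar X$, independent of $p'$. The argument
for \eqref{eq:fiber} applies also to its first nonzero Taylor coefficient at
$p$. This coefficient is constant in $p'$, and the thick part of $X_1$ has
infinite area. So the differential vanishes.
\end{proof}

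\begin{lemma}[Separating nodes]\label{lem:sep}
If $\gamma$ separates $X$, then $F$ is constant on $\cJ_\gamma$.
\end{lemma}
\begin{proof}
By symmetry and (N2), it suffices to show that each coefficient $u=a_{j0}$
vanishes. It is a derivative of $F$ along a deformation of the side containing
$p$. We regard it as a holomorphic function of the other side, and first show
that this function is constant.

If the other side has finite area, it is a closed surface of genus $h\geq1$ with
one marked point. By Proposition~\ref{prop:extension}, $u$ is holomorphic on the
compact space $\overline{\cM}_{h,1}$, and hence constant.

Otherwise use (N3). The surface $X_1$ has no cusps. By (N1), $|u|^2$ is integrable
over the thick positions of $p'$. The maximum principle on collars and
\eqref{eq:mtp} give $\int'|u|^2<\infty$. The mean of $|u|^2$ over a circle about
$p'$ is at least $|u(p')|^2$, and both have the same integral. Therefore $u$ does
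not depend on $p'$. Its differential is a quadratic differential $\dd u$ on $X_1$.

Let $\mu$ be supported in $X_1$ outside the disc of radius one about $p'$.
Cauchy's formula expresses $\partial_\mu u$ as an average of $\partial_\mu\phi$ over
$A$ and over a circle in $t$. For $\inj(p')\geq r$, the metrics of $X_1$ and $X_t$
are comparable on the support of $\mu$. Lemma~\ref{lem:second} gives
\[
 \int'_{\inj(p')\geq r}\ \int_{d(y,p')>1}|\dd u(y)|^2\,\dd y<\infty.
\]
Exchange $y$ and $p'$ by \eqref{eq:mtp}. Since the thick part of $X_1$ has infinite
area, $\dd u=0$. By (N2), $u$ is constant in this case too.

If the side containing $p'$ has positive genus, pinch a nonseparating curve on
it. By Lemma~\ref{lem:nonsep} and Proposition~\ref{prop:extension}, $u$ tends to
zero. Hence $u=0$.

In the remaining case $X_1$ is planar and has no cusps. It is not $\DD$, by
Lemma~\ref{lem:funnel}. Weighting $\int'$ by $|u|^2$ defines a finite measure on
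these framed surfaces. The action of $\PSL$ preserves $\int'$ and $u$. So does a
twist inside a subsurface $Y$, if the frame is carried by the piecewise isometry
defining the twist; this keeps the frame in $Y$. The measure is therefore
invariant and twist invariant. By Proposition~\ref{prop:planar}, it is zero.
\end{proof}

On a surface of infinite type, any two simple closed curves are disjoint from a
third essential one. Two disjoint curves can be pinched in one local family.
The constants in Lemmas~\ref{lem:nonsep} and~\ref{lem:sep} are therefore all
equal. We fix the additive constant in $F$ by requiring
\begin{equation}\label{eq:normalization}
 F=0\quad\text{on every }\cJ_\gamma.
\end{equation}
This normalization is homogeneous, measurable, and compatible with admissible
paths.

\section{The spectral gap}\label{sec:proof}
\begin{lemma}[Bounds near closed geodesics]\label{lem:twist}
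With the normalization \eqref{eq:normalization},
$\int_{\inj\leq L}w^2|F|^2<\infty$ for every $L$.
\end{lemma}
\begin{proof}
Cut $X$ along a simple closed geodesic $\gamma$ of length $\ell$. Use the conformal
coordinate of its collar in which $\gamma$ is the unit circle, and reglue by
$zz'=t$ with $|t|\leq1$. The center of this holomorphic disc lies in $\cJ_\gamma$,
and its boundary is the Fenchel--Nielsen twist circle. Thus $F$ has mean zero on
that circle. Its derivative in $\arg t$ is at most $C\ell\int_\gamma|\phi|$. Let
$N_\gamma$ be the neighborhood of width one of $\gamma$ in the annular cover. The
mean value inequality gives
\begin{equation}\label{eq:period}
 \Bigl(\int_\gamma|\phi|\Bigr)^2\leq C\ell\int_{N_\gamma}|\phi|^2.
\end{equation}
By Wirtinger's inequality, the mean of $\ell^{-3}|F|^2$ over the twist circle is
at most $C$ times the mean of $\int_{N_\gamma}|\phi|^2$.

Integrate over the pairs $(X,\gamma)$ with $\ell\leq2L$. The twist flow preserves
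this integral. The sets $N_\gamma$ cover each point at most $C_L$ times, so the
integral of $\ell^{-3}|F|^2$ over these pairs is finite. Assign to each point with
$\inj\leq L$ the simple closed geodesic homotopic to a shortest loop through it.
The integral of $w^2$ over the points assigned to $\gamma$ is at most $C_L/\ell$.
The lemma follows from \eqref{eq:mtp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We complete the contradiction begun in Section~\ref{sec:limit}.
Lemma~\ref{lem:twist} verifies \eqref{eq:local-F}. Proposition~\ref{prop:integrable}
and the Cauchy--Schwarz inequality on the thin part give
\[
 \int w|F||\phi|<\infty.
\]
We have $Z_2F=\phi$ and $Z_2\bar\phi=0$. The second assertion of
Proposition~\ref{prop:integrable} allows us to apply \eqref{eq:ibp} to
$\chi_rF\bar\phi$. This gives
\[
 \int\chi_r|\phi|^2=-\int F\bar\phi\,(Z_2\chi_r+\chi_r\dv Z_2).
\]
Let $r\to0$. By \eqref{eq:cutoff} and Lemmas~\ref{lem:surface}
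and~\ref{lem:div}, dominated convergence shows that $\int|\phi|^2$ is a constant
multiple of
\[
 \int F\bar\phi\,Z_1^2DB=\int Z_1\bigl(F\bar\phi\,Z_1DB\bigr).
\]
Here we used $Z_1F=Z_1\bar\phi=0$. The function in parentheses and its
$Z_1$-derivative are both integrable. Averaging against a test function on
$\PSL$ shows that the last integral is zero. This contradicts
\eqref{eq:nonzero}, and proves the lower bound.

For the upper bound, let $\operatorname{sys}$ denote the systole, and take
$f=\min\{\operatorname{sys},\epsilon_0\}^{1/2}$ with a small fixed $\epsilon_0$.
The first variation of length and \eqref{eq:period} show that $|\nabla f|$ is
bounded independently of $g$. By \cite{MP}, the variance of $f$ has a positive
limit. Its Rayleigh quotient is therefore bounded.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:concentration}]
Essential self-adjointness implies that the form domain of $\Delta_{\WP}$ is all
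of $H^1(\cM_g)$. This space contains the Lipschitz functions, since $\cM_g$ has
finite diameter. The first assertion follows from \eqref{eq:poincare} by the
theorem of Gromov and Milman \cite{GM}. The second follows from the spectral
theorem.
\end{proof}

\appendix
\section{Conventions in the cited results}\label{app:cited}
The WP metric is the $L^2$ metric on harmonic Beltrami differentials, for
surfaces of curvature $-1$. It is not divided by the area. Other standard
conventions differ by a numerical factor, which affects only $c$ and $C$.

Theorem~1 of \cite{JMMV} states that $\Delta_{\WP}$ is essentially self-adjoint
on the smooth compactly supported orbifold functions on $\cM_g$, and that its
spectrum is discrete.

The structure equations of Section~\ref{sec:frames} express three facts from
\cite{Sch,Wol86}. The harmonic horizontal lift preserves the area form. It is
orthogonal to the fibers for the curvature form of the relative canonical
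bundle. On the lifts of $\mu$ and $\bar\nu$, that form is a numerical multiple of
$D(\mu\bar\nu)$. The formula for the motion of the base point under
$[E_j,\bar E_k]$ follows because the curvature form is closed.

The main theorem of \cite{BBHM}, for $S^1$ and exponent $1/2$, states that any two
orientation-preserving diffeomorphisms can be joined by paths $h_\tau$ for which
$\int\|\dot h_\tau\circ h_\tau^{-1}\|_{H^{1/2}}\dd\tau$ is arbitrarily small.

From \cite{Mir07} we use the integration formula and the following description
of rays. A ray perpendicular to a geodesic boundary that meets itself or returns
to that boundary determines an embedded pair of pants. The starting points of
the rays determining a pair of pants with boundary lengths $x,y,z$ have measure
$\mathcal D(x,y,z)$. This computation takes place inside the pair of pants.
The twist fields are Hamiltonian, with Hamiltonians the length functions
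\cite{Wol83}. They span the tangent space because lengths of simple closed
geodesics give local coordinates.

By \cite{MP}, $\mathbb P_g(\operatorname{sys}>\epsilon)$ converges to
$\exp\bigl(-\int_0^\epsilon t^{-1}(\cosh t-1)\,\dd t\bigr)$. This is used only for
the upper bound. By \cite{GM}, a Poincar\'e inequality implies exponential
concentration of Lipschitz functions, with constants depending only on the
Poincar\'e constant.

\end{document}
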